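# Finite-time cavitation for the three-dimensional compressible Navier–Stokes equations with density-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the barotropic Navier–Stokes equations in $\mathbb R^3$ with viscosity coefficients $\alpha\rho^\delta$ and $\beta\rho^\delta$, where $\delta\le1$. Suppose that $\delta(2\alpha+3\beta)>2(2\alpha+\beta)$. For every adiabatic exponent $\gamma>1$ we construct smooth solutions with positive initial density that form a vacuum at one point in finite time. The density stays bounded, the velocity blows up, and we determine the rates and the profile. For $\delta\le 8/9$ there is an open set of such radial data. For $\delta=1$ the condition is $\beta>2\alpha$, and far-field vacuum is allowed. A converse theorem shows that the threshold is sharp for cavitation at the centre with bounded density.

## 1. Introduction

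We study
$$
\rho_t+\operatorname{div}(\rho\mathbf u)=0,\qquad 
\rho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla(A\rho^\gamma)=\operatorname{div}(\rho^\delta\,\mathbb S\mathbf u)\quad\text{in }\mathbb R^3, \tag{1.1}
$$
where $\mathbb S\mathbf u=\alpha(\nabla\mathbf u+\nabla\mathbf u^T)+\beta(\operatorname{div}\mathbf u)I$ and
$$A>0,\quad \gamma>1,\quad 0<\delta\le1,\quad \alpha>0,\quad 2\alpha+3\beta\ge0 .$$

For $\delta=1$, local regular solutions with far-field vacuum were constructed by Li–Pan–Zhu [1] in two dimensions and by Zhu [2] in three. Liu–Luo–Zhong [3] extended this theory to magnetohydrodynamics (MHD), in exterior domains and in $\mathbb R^3$. These works leave open whether the solutions are global. The two basic obstructions are implosion ($\rho\to\infty$) and cavitation ($\rho\to0$). Whether they occur is described in [6] as a fundamental open problem.

### Previous results

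* **Implosion.** For constant viscosity, implosion was proved by Merle–Raphaël–Rodnianski–Szeftel [4] and by Buckmaster–Cao-Labora–Gómez-Serrano [5]. Chen–Liu–Zhu [6] extended it to $0<\delta<\delta^*(\gamma)<1/2$, for suitable $\gamma<1+2/\sqrt3$.
* **Global regularity.** Under the Bresch–Desjardins (BD) relation $\beta=2(\delta-1)\alpha$, large radial solutions are global for suitable $\gamma$. Chen–Zhang–Zhu proved this for $\delta=1$ in [7] and for $7-2\sqrt{10}<\delta<1$ in [8]. See also Lei [9].
* **Vacuum at a wall.** For BD viscosities with $\delta>1$ in a ball, Huang–Li [10] constructed solutions that form a vacuum on the no-slip boundary. They also proved that, in their setting, no interior vacuum forms while the density is bounded.

To my knowledge, no smooth unforced solution with positive initial density was known to cavitate in the interior of the fluid. Nor was any singularity known to form from smooth finite-energy data with positive density when $1/2\le\delta\le1$.

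### Results

Fix a reference density $\rho_\infty$. It is either a positive constant or, if $\delta=1$, the function $(1+|x|^2)^{-\kappa}$ with $\kappa>\frac32\max\{1,\frac1{\gamma-1}\}$. We call data or solutions *smooth* if $(\log(\rho/\rho_\infty),\mathbf u)$ belongs to every $H^l(\mathbb R^3)$, continuously in time. In particular $\rho>0$. Put
$$\sigma=\frac{2\alpha+3\beta}{2\alpha+\beta}\in[0,3).$$
When $\delta\sigma>2$, which forces $\delta>2/3$, define
$$p=\frac6{\delta\sigma-2},\qquad \omega=2+(1-\delta)p,$$
and let $n<n_2$ be the roots of
$$\Pi(z)=z^2-(3+\delta p)z+\delta\sigma p.$$
We check in §3 that $2<n<3$.

**Theorem 1 (cavitation).** *Assume $\delta\sigma>2$ and let $\gamma>1$. Take either*

* *(a) $s=n/2$, or*
* *(b) $s=n$, provided that $n<\omega$. This holds whenever $\delta\le8/9$.*

*There are smooth radial data, equal to $(\rho_\infty,0)$ for $|x|\ge2$, whose solution has a finite lifespan $T$ and satisfies, for $0\le t<T$,*
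$$\rho(x,t)\asymp\big(|x|+(T-t)^{1/s}\big)^p\quad(|x|\le1),\qquad \rho\asymp\rho_\infty\quad(|x|\ge1),$$
$$\operatorname{div}\mathbf u(0,t)\asymp (T-t)^{-1},\qquad \|\mathbf u(t)\|_{L^\infty}\asymp(T-t)^{-(1-1/s)} .$$
*Moreover, for some $\lambda(t)\asymp(T-t)^{1/s}$, the function $\rho(\lambda y,t)/\rho(0,t)$ converges locally uniformly as $t\to T$ to the profile $\bar\rho(|y|)$ of Lemma 3.*

*In case (b), the same conclusions hold for all smooth radial data in an $H^6$ neighbourhood of these data.*

**Theorem 2 (sharpness).** *Assume $3\delta-2<\delta\sigma\le2$. Suppose that a smooth radial solution on $[0,T)$, $T<\infty$, has bounded density. Then its mean density on the balls $\{|x|<r\}$ has a positive lower bound, uniformly in $0<r\le1$ and $t<T$. In particular $\inf_{t<T}\rho(0,t)>0$.*

The line $\delta\sigma=3\delta-2$ is the BD relation. Above this line, radial solutions with bounded density can therefore cavitate at the centre **if and only if** $\delta\sigma>2$. For $\delta=1$ and $\beta>0$, the condition is $\beta>2\alpha$. Equivalently, the bulk viscosity exceeds $8/3$ times the shear viscosity.

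For $\delta=1$ and decaying $\rho_\infty$, our data have finite mass and energy. They also satisfy $(\rho_0^{(\gamma-1)/2},\mathbf u_0)\in H^3$ and $\nabla\log\rho_0\in D^1\cap D^2$. Taking the magnetic field to be zero, we conclude that the local regular solutions of the Cauchy problems in [2, 3] are not global in general when $\beta>2\alpha$. We make no claim about exterior domains, nonzero magnetic fields or nonradial perturbations.

### Idea of the proof

The singularity is governed by viscosity. A region of low density is less viscous than its surroundings, so tension makes it expand faster. When $\delta\sigma>2$, this feedback concentrates at a point, and inertia and pressure are of lower order there.

A weighted form of the BD effective velocity [11] is almost conserved along particle paths. This keeps the density close to a family of rescaled profiles. A maximum principle for the acceleration then controls the velocity. Case (a) also requires a one-parameter shooting argument.

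A quasi-stationary core combined with topological shooting is familiar from the type II blow-up of Herrero–Velázquez [12]. The fast dead-core formation of Guo–Souplet [13] is another analogue. We use no results from these two papers.

## 2. The equations

### Local theory

With $\varrho=\log(\rho/\rho_\infty)$, system (1.1) reads
$$\varrho_t+\mathbf u\cdot\nabla\varrho=-\operatorname{div}\mathbf u-\mathbf u\cdot\nabla\log\rho_\infty,$$
$$\mathbf u_t+\mathbf u\cdot\nabla\mathbf u=\operatorname{div}(\rho^{\delta-1}\mathbb S\mathbf u)+(\rho^{\delta-1}\mathbb S\mathbf u-A\gamma\rho^{\gamma-1}I)\nabla\log\rho .$$
For both choices of $\rho_\infty$, this is a transport equation coupled to a uniformly parabolic system. We use the classical local theory of such systems [14] in the following form.

**(LT)** Smooth data have a unique maximal smooth solution, which is radial if the data are. It depends continuously on the data on compact subintervals of its lifespan $[0,T)$. If $T<\infty$, then $\|(\varrho,\mathbf u)\|_{W^{1,\infty}}$ is unbounded on $[0,T)$.

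The last assertion is the usual $H^l$ energy estimate. Moser's inequalities make that estimate linear in the top norm when the $W^{1,\infty}$ norm is bounded, and the dissipation absorbs $\nabla^{l+1}\mathbf u$.

### Radial form

Rescaling $x$ and $t$ by the same factor, we assume $2\alpha+\beta=1$. Then $4\alpha=3-\sigma$. Write $r=|x|$, $\mathbf u=w(r,t)x$ and $u=rw$, and set
$$\Lambda=r\partial_r,\qquad D=\partial_t+w\Lambda,\qquad \theta=\operatorname{div}\mathbf u=3w+\Lambda w,$$
$$P=\Lambda\log\rho,\qquad m=r^2\rho^{1-\delta},\qquad b=A\gamma\rho^{\gamma-\delta},\qquad f=\frac3{r^3}\int_0^r\rho\,r'^2dr'.$$
Since $D\Lambda=\Lambda D-(\Lambda w)\Lambda$, the continuity equation gives
$$D\rho=-\theta\rho,\quad Df=-3wf,\quad DP=-\Lambda\theta-P\Lambda w,\quad Dm=(2w-(1-\delta)\theta)m. \tag{2.1}$$
The momentum equation is $\rho Du=(\rho^\delta\theta)_r-4\alpha(\rho^\delta)_rw-(A\rho^\gamma)_r$. Multiplying by $r\rho^{-\delta}$ gives
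$$m(Dw+w^2)=L_Pw-bP,\qquad L_P=\Lambda^2+(3+\delta P)\Lambda+\delta\sigma P. \tag{2.2}$$

Define
$$k=2-3\delta+\delta\sigma,\qquad j=\frac{k-1}3,\qquad g=\frac{Pf^j}m,\qquad G=g+wf^j .$$
Eliminating $\Lambda\theta$ between (2.1) and (2.2) yields $D(P/m)=-(Dw+w^2)+(3jw-b)P/m$. Hence
$$Dg+bg=-f^j(Dw+w^2),\qquad DG+bG=(b-kw)wf^j. \tag{2.3}$$
Equivalently, the effective velocity $v=u+\rho^{\delta-2}\rho_r=rGf^{-j}$ satisfies
$$Dv=(kw-b)(v-u). \tag{2.4}$$
The functions $\rho,w,f,g,G$ are smooth and even in $r$.

## 3. The profile

In §§3–6 we assume $\delta\sigma>2$. Then
$$\delta\sigma p=2(p+3),\qquad j=1-\delta+2/p,\qquad jp=\omega .$$
We have $\Pi(2)=4+2(1-\delta)p>0$ and $\Pi(\sigma)=\sigma(\sigma-3)<0$. Also $\delta p>6\delta/(3\delta-2)\ge6$. Therefore
$$2<n<\sigma<3,\qquad n_2=3+\delta p-n>6>2n. \tag{3.1}$$
If $\delta\le8/9$, then $(1-\delta)p>6(1-\delta)/(3\delta-2)\ge1$, so $\omega>3>n$.

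The profile is the density for which $g\equiv1$:
$$\bar\rho'=y\,\bar\rho^{\,2-\delta}\bar f^{-j},\qquad \bar f=\frac3{y^3}\int_0^y\bar\rho\,y'^2dy',\qquad\bar\rho(0)=1. \tag{3.2}$$
With $\Lambda=y\partial_y$ and $\langle y\rangle=(1+y^2)^{1/2}$, put
$$\bar P=\Lambda\log\bar\rho,\quad Z=\Lambda\log\bar f,\quad \phi=\frac{3(p-Z)}{p(3+Z)},\quad Q=-\frac{\Lambda\phi}\phi,\quad d=3+\delta\bar P-2Q .$$

**Lemma 3.** *Problem (3.2) has a global smooth even solution. It satisfies $L_{\bar P}\phi=0$, $\phi(0)=1$, and*
$$\bar\rho\asymp\bar f\asymp\langle y\rangle^p,\qquad \phi\asymp\langle y\rangle^{-n},\qquad 0\le Z\le\bar P\asymp y^2\langle y\rangle^{-2},$$
$$|\Lambda\phi|+|\Lambda^2\phi|\lesssim\bar P\phi,\qquad |\bar P-p|+|Z-p|+|Q-n|\lesssim\langle y\rangle^{-n}.$$
*Every $\Lambda^i\bar P$ is bounded. There are $N\ge1$ and $c>0$ such that*
$$d+2-(n+2)\frac{y^2}{y^2+N}\ge c\qquad\text{for all }y\ge0. \tag{3.3}$$

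*Proof.* The integrated equation is a contraction on even holomorphic functions close to $1$ on a small disc. This gives a local solution, with $\bar P\sim y^2$, $Z\sim 3y^2/5$ and $Q\sim\delta\sigma y^2/5$ as $y\to0$. Since $3+Z=3\bar\rho/\bar f$,
$$\Lambda\bar P=\bar P\big(2+(1-\delta)\bar P-jZ\big),\qquad \Lambda Z=(3+Z)(\bar P-Z). \tag{3.4}$$
Substitution gives
$$\frac{p(3+Z)}{3(p+3)}L_{\bar P}\phi=-\Lambda\bar P+(1-\delta)\bar P(\bar P-Z)+\frac2p\bar P(p-Z)=0 .$$
Consequently
$$\Lambda Q=\delta\bar P(\sigma-Q)-Q(3-Q),\qquad Q=\frac{(p+3)(\bar P-Z)}{p-Z}. \tag{3.5}$$

The right side of the first equation is positive at $Q=0$ and negative at $Q=\sigma$. Thus $0<Q<\sigma$ for $y>0$, and $\phi$ cannot vanish. The second equation now gives $0<Z<\bar P<p$. The solution is therefore global, and (3.4) bounds every $\Lambda^i\bar P$.

By (3.4), $Z$ increases and $\Lambda\log\bar P\ge2(1-Z/p)>0$. Since $\bar P$ is bounded, both $Z$ and $\bar P$ increase to $p$. Differentiating (3.5) gives
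$$\Lambda^2Q=(2Q-3-\delta\bar P)\Lambda Q+\delta(\sigma-Q)\Lambda\bar P ,$$
so $\Lambda Q$ stays positive. The limit of $Q$ is a root of $\Pi$ not exceeding $\sigma$, and hence equals $n$.

The positive function $X=(n-Q)/\phi$ satisfies
$$\Lambda X=-(n_2-2Q)X+\delta(\sigma-Q)(p-\bar P)/\phi .$$
Here $n_2-2Q\ge n_2-2n>0$ and $p-\bar P\le p-Z\lesssim\phi$. Thus $X$ is bounded. Since $\phi$ decays at least like a power of $y$, we get $\int_1^\infty(n-Q)\,dy/y<\infty$, and so $\phi\asymp\langle y\rangle^{-n}$. The remaining estimates follow by integration and from $L_{\bar P}\phi=0$.

Finally, $\Lambda Q>0$ and $\sigma<3$ imply $\delta\bar P\ge Q$. Hence $d\ge3-Q>0$. At infinity, $d\to n_2-n>n$. So (3.3) holds for large $y$ whatever $N$ is, and it holds on the remaining bounded interval if $N$ is large. ∎

For a scale $\lambda>0$ we now write
$$R=(r^2+N\lambda^2)^{1/2},\qquad q=r^2/R^2,\qquad \Phi=\lambda^{-n}\phi(r/\lambda)\asymp R^{-n},$$
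and we evaluate $\bar P,Z,Q,d$ at $y=r/\lambda$. Lemma 3 gives
$$|\Lambda\Phi|+|\Lambda^2\Phi|\lesssim q\Phi,\qquad|\lambda\partial_\lambda\Phi|=(n-Q)\Phi\lesssim(\lambda/R)^n\Phi. \tag{3.6}$$

**Lemma 4.** *Let $0\le e<n$, and let $F$ be smooth and even with $|F|\le qR^{-e}$ on $[0,r_1]$. The smooth even solution of $L_{\bar P}W=F$, $W(0)=0$, satisfies*
$$|W|+|\Lambda W|+|\Lambda^2W|\le CqR^{-e}\quad\text{on }[0,r_1],$$
*with $C$ independent of $\lambda$ and $r_1$.*

*Proof.* With $\mu=r^3\bar\rho(r/\lambda)^\delta$, the equation is $\Lambda\big(\mu\Phi^2\Lambda(W/\Phi)\big)=\mu\Phi F$. Two integrations from $0$ give existence and uniqueness.

Since $3+\delta p-n-e=n_2-e>0$, we have $\int_0^r\mu\Phi|F|\,dr'/r'\lesssim\mu\Phi qR^{-e}$. Thus $|\Lambda(W/\Phi)|\lesssim qR^{n-e}$. As $e<n$, a second integration gives $|W/\Phi|\lesssim qR^{n-e}$. The equation then bounds $\Lambda^2W$. ∎

## 4. Initial data and bootstrap assumptions

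A subscript $c$ denotes the value at $r=0$. As long as $\rho_{rr}(0,t)>0$, define
$$\lambda(t)^{-2}=\frac{\rho_{rr}(0,t)}{\rho_c(t)},\qquad a(t)=w(0,t),\qquad (\rho_\lambda,f_\lambda)=\rho_c\cdot(\bar\rho,\bar f)(r/\lambda).$$
Then
$$g_c=\rho_c^{2/p}\lambda^{-2}. \tag{4.1}$$
From now on $R,q,\Phi,\bar P$ are taken at the scale $\lambda(t)$.

In both cases of Theorem 1 we have $1<s<\omega$. Put
$$\varepsilon=\min\{1,\omega-s\},\qquad J_*=\Big(\frac{2p}{3n}\Big)^{1/2},\qquad h=\lambda^{2n-2s}R^{-n}.$$
Checking $s=n/2$ and $s=n$ separately shows that
$$(1+h)\Phi\asymp R^{-2s}\qquad\text{when }R\lesssim1. \tag{4.2}$$

**Constants.** We choose a large constant $K$, then a small radius $\tau$, and finally a small initial scale $\lambda_0$. The constants $c,C$ and those implicit in $\lesssim,\asymp,O(\cdot)$ are independent of these three choices. The constants $C_K$ may depend on $K$, but not on $\tau$ or $\lambda_0$. In particular, $C_K\tau^\varepsilon$ can be made as small as we wish. The symbol $o(1)$ refers to $\lambda_0\to0$ with all other choices fixed.

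### The data

Start with the density $\lambda_0^p\bar\rho(r/\lambda_0)$. Using its coefficients $m$ and $b$, solve
$$L_{\bar P}W_0=-m\Phi+b\bar P,\qquad W_0(0)=0,\qquad 0\le r\le2 .$$
The right side is $O(q(R^{\omega-n}+1))=O(qR^{\varepsilon-s})$, so Lemma 4 applies with $e=s-\varepsilon$.

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\zeta\in[J_*/3,3J_*]$ set
$$\log\rho_0=\chi\log\big(\lambda_0^p\bar\rho(r/\lambda_0)\big)+(1-\chi)\log\rho_\infty,\qquad w_0=\chi\,(\zeta\lambda_0^{n-s}\Phi+W_0). \tag{4.3}$$
At $t=0$ and for $r\le1$, we have $g=1$ and, by (2.2), $Dw+\Phi=-w_0^2$. Using (4.2), we obtain the following properties at $t=0$.

* **(D1)** $\lambda\le2\lambda_0$, $g_c=1+o(1)$ and $a\lambda^s=\zeta+o(1)$.
* **(D2)** For $r\le1$,
$$|P-\bar P|+|\log(\rho/\rho_\lambda)|\le q/2,\qquad |g-g_c|\le qR^\varepsilon,$$
$$|w|+|\Lambda w|/q\le CR^{-s},\qquad |Dw+\Phi|\le C(h+R^\varepsilon)\Phi.$$
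* **(D3)** On $r\ge\tau/4$, the functions $\rho$ and $\rho^{\delta-1}$ are bounded, and $u$ and $(\log\rho)_r$ are bounded in $C^3$, uniformly in $\lambda_0$.

For (D3), use the equation for $W_0$ and the bounds on $\Lambda^i\bar P$.

The estimates below use only (D1)–(D3). For fixed $\lambda_0$, these properties persist under sufficiently small radial perturbations in $H^6\subset C^4$, once the unspecified constants in them are doubled.

### The bootstrap assumptions

Suppose that the following hold on an interval $[0,t_1]$ within the lifespan.

* **(B1)** $J_*/4\le a\lambda^s\le4J_*$.
* **(B2)** $1/2\le g_c\le2$ and $\lambda\le3\lambda_0$.
* **(B3)** For $r\le\tau$: $\ |P-\bar P|+|\log(\rho/\rho_\lambda)|\le q$.
* **(B4)** For $r\le\tau$: $\ |w|+|\Lambda w|/q\le KR^{-s}$ and $|Dw|\le KR^{-2s}$.
* **(B5)** For $r\ge\tau$: each of $u,\ u_r,\ \log\rho,\ (\log\rho)_r$ differs from its initial value by at most $1$.

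For large $K$ these hold with room to spare at $t=0$. The weighted suprema involved are continuous in time.

**Proposition 5.** *For suitable $K,\tau$ and all small $\lambda_0$, assumptions (B1)–(B5) on $[0,t_1]$ imply (B2)–(B5) on $[0,t_1]$ with strictly better constants.*

## 5. Proof of Proposition 5

For $r\le\tau$ we may assume $R\le3\tau/2<1$. There, (4.1), (B2) and (B3) give
$$\rho\asymp f\asymp R^p,\quad f^j\asymp R^\omega,\quad m\asymp qR^\omega,\quad b\lesssim1,\quad |P|+|\Lambda\log f|\lesssim q. \tag{5.1}$$
For the last bound, note that $\Lambda f$ is the mean of $\Lambda\rho$ over the ball of radius $r$. We repeatedly use $R^{\omega-s}\le R^\varepsilon$.

### Step 1. The scale

Equation (2.3) at $r=0$ gives $|g_c'|\le C_K\lambda^{\varepsilon-s}$. Since $\rho_c'=-3a\rho_c$, differentiating (4.1) yields
$$(\lambda^s)'=-\frac{3s}p\,a\lambda^s+O(C_K\lambda^\varepsilon). \tag{5.2}$$
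By (B1), $-(\lambda^s)'\asymp1$. Thus $\lambda$ decreases, and
$$dt\asymp\lambda^{s-1}|d\lambda|,\qquad t_1\lesssim\lambda_0^s,\qquad |g_c(t)-g_c(0)|\le C_K\lambda_0^\varepsilon. \tag{5.3}$$
This improves (B2).

### Step 2. The outer region

In this step, bounds may depend on $K$ and $\tau$, but not on $\lambda_0$.

On $r\ge\tau/4$, the assumptions bound $u$, $u_r$, $(\log\rho)_r$, $\rho$ and $\rho^{\pm(1-\delta)}$. By (2.1), $\log\rho$, $\rho^{\delta-1}$ and $b$ are Lipschitz in $(r,t)$ there. Particles in this region move a distance $o(1)$, because $t_1=o(1)$.

Equation (2.4) is a linear ODE along particle paths, with coefficients and data that are Lipschitz in $r$. Hence $v$ is bounded and Lipschitz in $(r,t)$ on $r\ge\tau/3$. The velocity satisfies
$$u_t-\rho^{\delta-1}u_{rr}=2\rho^{\delta-1}(u/r)_r-uu_r+(v-u)\big(\delta u_r+\delta(\sigma-1)u/r-b\big).$$
This equation is uniformly parabolic, with a Lipschitz leading coefficient, a bounded right side and $C^3$ data.

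We apply the standard spatially local estimates up to the initial time [15, Ch. IV]. The $L^l$ estimates with large $l$ bound $u$ and $u_r$ in $C^{1/2,1/4}$ on $r\ge2\tau/5$. The right side is then bounded in the same space. The Schauder estimates therefore bound $u$ in $C^{2+1/2,1+1/4}$ on $r\ge\tau/2$. Since $t_1=o(1)$,
$$u,\ u_r,\ u_t,\ \log\rho,\ (\log\rho)_r\ \text{ differ from their initial values by }o(1),\text{ uniformly on }r\ge\tau/2. \tag{5.4}$$
This improves (B5).

### Step 3. The function $g$ is almost constant in space

We claim that
$$|g-g_c|\le C_KR^\varepsilon\qquad(r\le\tau). \tag{5.5}$$
For $\tau/2\le r\le\tau$, this follows from (D2), (5.3), (5.4) and $f_t=-3\rho w$.

Now consider a particle located in $r\le\tau/2$ at time $t$. By Step 2, it was in $r\le\tau$ at all earlier times. The length $\ell=(r^3f)^{1/(p+3)}$ is constant along its path. By (5.1), $\ell^{p+3}\asymp q^{3/2}R^{p+3}$. Hence, along the path,
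$$R\asymp\ell+\lambda,\qquad q\lesssim(\ell/R)^2. \tag{5.6}$$

Let $\Theta=(b-kw)wf^j$. By (2.3), the difference $E=G-G_c$ satisfies
$$DE+bE=(\Theta-\Theta_c)-(b-b_c)G_c .$$
By (B4) and (5.1), $|G_c|\lesssim1$ and $|\Lambda\Theta|+|\Lambda b|\le C_KqR^{\varepsilon-s}$. Integrating in $r$ and using $\varepsilon<s$, we bound the right side by $C_Kq\lambda^{\varepsilon-s}$.

Initially, (D2), (5.1) and (5.6) give $|E|\lesssim qR^\varepsilon\lesssim\ell^\varepsilon$. Since $b\ge0$, (5.3) and (5.6) yield
$$|E|\le C\ell^\varepsilon+C_K\int_0^\infty\frac{\ell^2}{(\ell+\lambda)^2}\lambda^{\varepsilon-1}d\lambda\le C_K\ell^\varepsilon\le C_KR^\varepsilon .$$
Finally $|w|f^j+|a|f_c^j\le C_KR^\varepsilon$. This proves (5.5).

### Step 4. The density

Fix $t$ and let $U=(\log(\rho/\rho_\lambda),\log(f/f_\lambda))$. We have $P=gr^2\rho^{1-\delta}f^{-j}$ and, by (4.1), $\bar P=g_cr^2\rho_\lambda^{1-\delta}f_\lambda^{-j}$. Therefore
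$$\Lambda U_1=\bar P\Big(\frac g{g_c}e^{(1-\delta)U_1-jU_2}-1\Big),\qquad\Lambda U_2=(3+Z)(e^{U_1-U_2}-1). \tag{5.7}$$
As $U$ is bounded by (B3), (5.5) turns this into
$$\Lambda U=\mathcal AU+O(C_KqR^\varepsilon+|U|^2),\qquad 
\mathcal A=\begin{pmatrix}(1-\delta)\bar P&-j\bar P\\3+Z&-3-Z\end{pmatrix}.$$

The limit of $\mathcal A$ at $y=0$ has eigenvalues $0$ and $-3$. Its limit at infinity has trace $-(3+\delta p)$ and determinant $2(p+3)$, so its eigenvalues are $-n$ and $-n_2$. Both limits generate bounded semigroups. By Lemma 3, both are approached at a rate integrable with respect to $dy/y$. Gronwall's inequality shows that the forward propagator of $\Lambda U=\mathcal AU$ is uniformly bounded.

Since $U=O(r^2)$ at the origin, Duhamel's formula gives
$$|U(r)|\le C_KqR^\varepsilon+C\int_0^r|U|^2\,\frac{dr'}{r'} .$$
Near $r=0$ the integral is $o(r^2)$, so $|U|\le2C_KqR^\varepsilon$ there. As long as this bound holds, the integral term is at most $CC_K^2\tau^\varepsilon qR^\varepsilon$. For small $\tau$, the bound therefore extends to $r=\tau$. Together with (5.7), this proves
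$$|U|+|P-\bar P|\le C_KqR^\varepsilon, \tag{5.8}$$
which improves (B3).

### Step 5. The velocity

Write $w=a\lambda^n\Phi+W$, so that $W(0,t)=0$. By (2.2), (B4) and (5.8),
$$L_{\bar P}W=m(Dw+w^2)+bP-\delta(P-\bar P)(\Lambda w+\sigma w)=O(C_KqR^{\varepsilon-s}).$$
Lemma 4 gives
$$|W|+|\Lambda W|+|\Lambda^2W|\le C_KqR^{\varepsilon-s}. \tag{5.9}$$
Combining this with (B1), (3.6) and (5.2), we obtain
$$S:=|w|+b+\frac{|\Lambda w|+|\Lambda^2w|}q+\frac{|D\Phi|}\Phi\le C\lambda^{n-s}R^{-n}+C_KR^{\varepsilon-s}\le CR^{-s}. \tag{5.10}$$
The last constant is independent of $K$ once $\tau$ is small. This improves the first part of (B4) if $K$ is large.

### Step 6. The acceleration

Let $\mathcal P=mD-L_P$. Applying $D$ to (2.2) gives
$$\begin{aligned}\mathcal P(Dw)={}&-2mwDw-(Dm)(Dw+w^2)-3\Lambda w\,\Lambda^2w-(3+\delta P)(\Lambda w)^2\\&+(DP)(\delta\Lambda w+\delta\sigma w-b)+(\gamma-\delta)b\theta P .\end{aligned}$$
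By (2.1), $|Dm|\lesssim mS$ and $|DP|\lesssim qS$. Thus
$$|\mathcal P(Dw)|\lesssim qS^2+mS(|Dw|+S^2).$$
Since $L_{\bar P}\Phi=0$, (5.8) and (5.10) also give
$$|\mathcal P\Phi|\le C_KqR^\varepsilon\Phi. \tag{5.11}$$
Set $B=Dw+\Phi$. Using (5.10), (B4) and (4.2), we find that for small $\tau$,
$$|\mathcal PB|\le Cqh\Phi+C_KqR^{\varepsilon-2s}\le q\,(Ch+C_KR^\varepsilon)\Phi. \tag{5.12}$$

We now construct a barrier. For any exponent $e$,
$$\mathcal P(R^e\Phi)=R^e\mathcal P\Phi+m\Phi\,\partial_tR^e-eqR^e\Phi\big[d+2+(e-2)q+\delta(P-\bar P)-mw\big].$$
For $e=-n$ and $e=\varepsilon$, the bracket has a positive lower bound, by (3.3), (5.8) and (5.10). Moreover $\partial_tR\le0$. Together with (5.11), this gives, for small $\tau$,
$$\mathcal P(R^{-n}\Phi)\ge cqR^{-n}\Phi,\qquad \mathcal P\big(((3\tau)^\varepsilon-R^\varepsilon)\Phi\big)\ge cqR^\varepsilon\Phi .$$

If $s=n$, then $h=R^{-n}$. If $s=n/2$, then $h=\lambda^nR^{-n}$, and $m|(\lambda^n)'|R^{-n}\lesssim qR^{\omega-s}$. In both cases,
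$$\mathcal P(h\Phi)\ge cqh\Phi-CqR^\varepsilon\Phi .$$
Define
$$\Xi=C_1h\Phi+C_2\big((3\tau)^\varepsilon-R^\varepsilon\big)\Phi .$$
Choose $C_1$ large and independent of $K$. Then choose $C_2$ large, depending on $K$ but not on $\tau$. By (5.12) and (D2), we obtain $\mathcal P\Xi\ge|\mathcal PB|$ for $r\le\tau$, and $\Xi\ge2|B|$ at $t=0$.

At $r=\tau$, both $B$ and $\Xi$ change by $o(1)$, by (5.4) and (3.6), while $\Xi\gtrsim\tau^{\varepsilon-n}$. Hence $\Xi\ge|B|$ on the whole parabolic boundary.

The operator
$$r^{-2}\mathcal P=\rho^{1-\delta}D-\partial_r^2-\frac4r\partial_r-\delta\frac{P}{r^2}(\Lambda+\sigma)$$
is uniformly parabolic on $[0,t_1]$ and has smooth coefficients, when viewed on radial functions on a ball in $\mathbb R^5$. The comparison principle gives $|B|\le\Xi$. Thus
$$|Dw+\Phi|\le(C_1h+C_K\tau^\varepsilon)\Phi. \tag{5.13}$$
By (4.2), $|Dw|\le CR^{-2s}$ with $C$ independent of $K$. This improves the second part of (B4) and proves Proposition 5. ∎

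## 6. Proof of Theorem 1

It remains to keep (B1) valid throughout the lifespan.

### Case (b): $s=n$

Take $\zeta=J_*$. By (5.9),
$$a\lambda^n=(w/\Phi)(\tau,t)+O(C_K\tau^\varepsilon).$$
By (5.4) and (3.6), the first term on the right changes by $o(1)$ on $[0,t_1]$. Hence $a\lambda^n=J_*+O(C_K\tau^\varepsilon)+o(1)$, which improves (B1). By continuity, (B1)–(B5) hold throughout the lifespan.

Only (D1)–(D3) were used. The same conclusion therefore holds for all smooth radial data in an $H^6$ neighbourhood.

### Case (a): $s=n/2$

Let $Y$ be a large constant, fixed before $\lambda_0$, and define
$$J(t)=\lambda^{-s}\,(w/\Phi)(Y\lambda(t),t).$$
While (B1)–(B5) hold, (5.9) gives
$$J=a\lambda^s+o(1),\qquad |\Lambda(w/\Phi)|\le C_KR^{s+\varepsilon}. \tag{6.1}$$
With the right side evaluated at $r=Y\lambda$,
$$(\lambda^sJ)'=\frac{Dw}\Phi-\frac w\Phi\,\frac{D\Phi}\Phi+\Big(\frac{\lambda'}\lambda-w\Big)\Lambda\frac w\Phi .$$
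By (5.13), the first term is $-1+O(Y^{-n}+C_K\tau^\varepsilon)$. By (5.10), the second is $O(Y^{-n})+o(1)$. By (6.1), the third is $o(1)$.

Since $3s/p=J_*^{-2}$, (5.2) now shows that, for large $Y$ and small $\tau$ and $\lambda_0$,
$$\Big|\lambda^sJ'-\Big(\frac{J^2}{J_*^2}-1\Big)\Big|\le\frac12. \tag{6.2}$$

Let $I=[J_*/2,2J_*]$. For the data (4.3), $J(0)-\zeta$ is $o(1)$ and independent of $\zeta$. We may therefore parametrize these data by $J(0)\in I$.

As long as $J\in I$, (6.1) improves (B1). By Proposition 5, all the bootstrap assumptions then persist. By (6.2), $J'<0$ when $J=J_*/2$, and $J'>0$ when $J=2J_*$.

Let $I_-$ be the set of parameters for which $J$ reaches $\partial I$ during the lifespan and does so first at the lower endpoint. Define $I_+$ in the same way for the upper endpoint. These sets are disjoint, and each contains the corresponding endpoint of $I$. They are relatively open, by transversality and the continuous dependence in (LT).

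Since $I$ is connected, some parameter belongs to neither set. For that parameter, (B1)–(B5) hold throughout the lifespan.

### Conclusion in both cases

By (5.3), the lifespan satisfies $T\lesssim\lambda_0^s<\infty$. If the decreasing function $\lambda$ had a positive limit at $T$, then (B2)–(B5) would bound $(\varrho,\mathbf u)$ in $W^{1,\infty}$. This contradicts (LT). Hence $\lambda\to0$, and (5.2) gives
$$\lambda^s\asymp T-t .$$

The density bounds in Theorem 1 follow from (5.1) and (B5). Next,
$$\operatorname{div}\mathbf u(0,t)=3a\asymp\lambda^{-s}\asymp(T-t)^{-1}.$$
By (5.10), $|u|\lesssim\lambda^{1-s}$ for $r\le\tau$. By (5.9), $u(\lambda,t)\asymp\lambda^{1-s}$. By (B5), $u$ is bounded for $r\ge\tau$. These three facts give the rate for $\|\mathbf u\|_{L^\infty}$. Finally, (5.8) at $r=\lambda|y|$ gives the convergence to $\bar\rho$. ∎

## 7. Proof of Theorem 2

The hypothesis says that $k>0$ and $j\le1-\delta$. In this section, constants may depend on the solution and on $T$. The functions $f$ and $b$ are bounded above.

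**Confinement of mass.** The mass coordinate $M=r^3f$ is constant along particle paths. Let $r(M,t)$ be its inverse, and fix $M_1>0$ with $2M_1<\sup_rM$. The energy inequality bounds $\int u^2dM$. Since $\partial_tr(M,t)=u$,
$$M_1\,r(M_1,t)\le\int_{M_1}^{2M_1}r(M,t)\,dM\le C .$$
So there is $R_1\ge1$ with $M(R_1,t)\ge M_1$ for all $t<T$.

**An upper bound for the effective velocity.** We claim that
$$v\le C_0f^{\delta-1}\qquad\text{where }M\le M_1. \tag{7.1}$$
Note that $(b-kw)w\le b^2/(4k)\le C$. If $k\le1$, then (2.4) gives
$$D(vr^{-k})+b\,vr^{-k}=r^{1-k}(b-kw)w\le C .$$
Initially $vr^{-k}$ is bounded in this region. Hence $v\le Cr^k\le C$, which implies (7.1).

If $k>1$, then $0<j\le1-\delta$, and (2.3) gives $G\le C$. Hence $v=rGf^{-j}\le Cf^{-j}$, which again implies (7.1).

**Comparison.** Let $\underline\rho=\eta e^{\nu r}$, and let $\underline f$ be its mean over the ball of radius $r$. Integrating $(r^3\underline\rho)'=(3+\nu r)r^2\underline\rho$ shows that $\underline\rho\le(1+\nu r/3)\underline f$. Because $\delta>0$, we can choose $\nu$ so large that
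$$\nu>C_0(1+\nu R_1/3)^{1-\delta}.$$
Then choose $\eta>0$ so small that $\underline f<f(\cdot,0)$ on $[0,R_1]$ and $R_1^3\underline f(R_1)<M_1$.

Suppose that $f$ first touches $\underline f$ on $[0,R_1]$ at a point $(r_0,t_0)$ with $t_0<T$. We have $r_0\ne R_1$ by the choice of $R_1$ and $\eta$. We have $r_0\ne0$ because $f_r(0,t_0)=0<\underline f'(0)$.

Thus $M-r^3\underline f$ has an interior minimum, equal to zero, at $r_0$. At this point,
$$\rho=\underline\rho,\qquad\rho_r\ge\nu\rho,\qquad M_t=-3r^2\rho u\le0 .$$
Hence $u\ge0$ there, and
$$v\ge\nu\underline\rho^{\,\delta-1}\ge\nu(1+\nu R_1/3)^{\delta-1}f^{\delta-1}>C_0f^{\delta-1}.$$
Since $M(r_0,t_0)<M_1$, this contradicts (7.1). Therefore $f>\underline f\ge\eta$ on $[0,R_1]\times[0,T)$. ∎
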